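\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{notation}[defn]{Notation}
\newtheorem{recoll}[defn]{Recollection}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\RP}{\R\mathrm{P}}
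\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\imap}{\underline{\operatorname{map}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\colim}{colim}

\title{The dualizing sphere of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Spivak fibration of rings of $S$-integers, of local fields, and of all regular quasi-projective schemes over $\Z[1/\ell]$. That is, we lift Artin--Verdier duality to étale sheaves of spectra, with an explicit dualizing sphere. For $\Z[1/2]$ this sphere is not the Tate twist, nor any shift of the Thom spectrum of a virtual algebraic vector bundle. It is the suspension of the conic $x^2+y^2+z^2=0$. As an application, we prove that the obstruction to rational points coming from stable homotopy theory is equal to the Brauer--Manin obstruction.
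\end{abstract}

\tableofcontents

\section*{Introduction}

On a smooth manifold $M$, Poincaré duality with integral coefficients is twisted by the orientation sheaf. If one allows spectra as coefficients, the orientation sheaf has to be replaced by the sphere bundle $S^{TM}$. This is Atiyah duality \cite{Ati}. Spivak \cite{Spi} showed that every Poincaré complex carries a unique stable spherical fibration of this kind, the inverse of his normal fibration. We call it the \emph{dualizing sphere}. Wu's formula computes its Stiefel--Whitney classes.

By Artin--Verdier duality \cite{Maz,Mil}, the spectrum of a ring of integers behaves like a $3$-manifold whose orientation sheaf is the Tate twist. It should therefore have a dualizing sphere, and the problem is to say which one. The obvious candidate is $\Sigma\PP^1$, whose motive is $\Z(1)[3]$. So far the duality has been made explicit for particular cohomology theories. For $K(1)$-local algebraic $K$-theory at odd primes this is due to Blumberg and Mandell \cite{BM}; see also Clausen \cite{Cla}, and Cho \cite{Cho} for the prime $2$. For mod $2$ cohomology with its Steenrod operations, Carmeli, Shusterman and Zehavi \cite{CSZ} recently extended Feng's Wu formula over finite fields \cite{Fen} to arithmetic bases. They find that a ring of $S$-integers has total Stiefel--Whitney class
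\[(1+\beta)^3,\]
where $\beta$ is the Kummer class of $-1$. They represent this class by the trivial bundle $\cO^{\oplus3}$ and leave its meaning open. That bundle cannot itself be the tangent bundle, because its Thom spectrum has Tate twist $3$ instead of $1$.

We solve the problem at every prime $\ell$ which is invertible on the scheme. Let $C$ be the following curve over $\Z[1/\ell]$:
\[C=\{x^2+y^2+z^2=0\}\subset\PP^2\quad\text{if }\ell=2,\qquad\qquad C=\PP^1\quad\text{if $\ell$ is odd}.\]
Write $\omega$ for the unreduced suspension of $C$, viewed as an $\ell$-complete étale sheaf of spectra. Let $I$ be the $\ell$-primary Brown--Comenetz spectrum, and let $\hG_c$ be compactly supported cohomology with the usual Tate modification at the real places.

\begin{introthm}[Theorems \ref{thm:base} and \ref{thm:regular}, Corollary \ref{cor:number}]\label{thmA}
Let $X$ be a regular quasi-projective $\Z[1/\ell]$-scheme with virtual tangent bundle $T_X$, and put $\omega_X=\Th(T_X)\otimes\omega$. There is an equivalence
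\[\map(F,\omega_X\otimes I)\simeq\map(\hG_c(X,F),I),\]
natural in the $\ell$-power torsion étale hypersheaf of spectra $F$ on $X$. No other sphere has this property.

If $X$ is the spectrum of a ring of $S$-integers, then $\omega_X\simeq\omega$. The dualizing sphere of a nonarchimedean local field of characteristic different from $\ell$ is $\Sigma^{-1}\omega$.
\end{introthm}

Thus the conic plays the role of the unit tangent bundle of $\Spec\Z[1/2]$. For odd $\ell$ the theorem confirms the obvious guess, and its proof is easy. At the prime $2$ the guess is wrong:

\begin{introthm}[Proposition \ref{prop:sw}, Theorem \ref{thm:twist}]\label{thmB}
Let $\ell=2$. The total Stiefel--Whitney class of $\omega$ is $(1+\beta)^3$. Let $k$ be a finitely generated field or a nonarchimedean local field, of characteristic different from $2$. Then $\omega_k$ is a shift of the Thom spectrum of a virtual vector bundle if and only if $-1$ is a sum of two squares in $k$. In particular, the Tate twist is not dualizing for $\Z[1/2]$, nor for $\Q_2$.
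\end{introthm}

\begin{rmk*}
Schlank and Stojanoska have announced in lectures a Poitou--Tate duality for spectra, with a view towards rational points. We know of no written account with which to compare. The idea of such a duality is not new here, and the existence of \emph{some} dualizing object is a formal consequence of Brown representability. The content of Theorem~\ref{thmA} is its identification.
\end{rmk*}

The duality also determines what stable homotopy theory says about rational points. Harpaz and Schlank \cite{HS} showed that the obstruction defined by the étale homotopy type of a variety is the étale Brauer--Manin obstruction, while the one defined by its homology is the Brauer--Manin obstruction. The stable homotopy type lies between the two. We write $X(\Ad_K)^{\mathrm{st}}$ for the corresponding set of adelic points (Definition~\ref{def:st}).

\begin{introthm}[Theorem \ref{thm:points}]\label{thmC}
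For every smooth geometrically connected variety $X$ over a number field $K$, we have $X(\Ad_K)^{\mathrm{st}}=X(\Ad_K)^{\Br}$.
\end{introthm}

The proofs use Bachmann's rigidity theorem to pass from motivic spectra to étale sheaves, and then climb the Postnikov tower of the topological sphere. Mattis and Tubach \cite{MT} use this technique to study the powers of the Hopf map. In our situation the real place contributes infinitely many potential obstructions. We remove all of them at once by observing that $C(\CC)$ is the $2$-sphere with its antipodal involution.

\section{Recollections on étale sheaves of spectra}

Fix a prime $\ell$, and put $B=\Spec\Z[1/\ell]$ and $\mu=\mu_{\ell^\infty}$. All schemes are noetherian $B$-schemes. We write $\Shv(X)$ for the $\infty$-category of hypercomplete sheaves of spectra on the small étale site of $X$. A sheaf is \emph{truncated} if $\pi_nF=0$ for $n\gg0$. We view abelian sheaves as objects of the heart and spectra as constant sheaves, and we often omit pullbacks from the notation.

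\begin{recoll}\label{rec:cont}
If $F$ is truncated, each homotopy group of $\Gamma(X,F)$ involves only finitely many homotopy sheaves of $F$. The usual continuity properties of étale cohomology therefore carry over. Global sections and direct images commute with filtered colimits of uniformly truncated sheaves, and sections of truncated sheaves spread out from generic fibers.

If $X$ is of finite type over $B$, or is the spectrum of a local field, then every object of $\Shv(X)$ is the limit of its Postnikov tower \cite[Example 2.14 and Lemma 2.16]{Bac}.
\end{recoll}

\begin{defn}
Let $\cD(X)\subset\Shv(X)$ be the full subcategory of objects whose homotopy sheaves are $\ell$-power torsion. A \emph{sphere} of dimension $n$ on $X$ is an invertible object of $\Shv(X)^\wedge_\ell$ whose $\ell$-completed geometric stalks are equivalent to $\Sigma^n\Sph^\wedge_\ell$. We allow $n$ to vary between connected components.
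\end{defn}

Completion identifies $\cD(X)$ with $\Shv(X)^\wedge_\ell$. If $E$ is a sphere of dimension $n$, then $\Sigma^{-n}E\otimes-$ is a t-exact autoequivalence of $\cD(X)$.

\begin{recoll}[Rigidity]\label{rec:six}
By \cite{Bac} and \cite[Theorem 3.1]{BH}, the category $\Shv(X)^\wedge_\ell$ is equivalent to that of $\ell$-complete étale motivic spectra over $X$, compatibly with pullbacks and tensor products. Hence Ayoub's six operations \cite{Ayo} are defined on the categories $\cD(X)$. We use the following facts.
\begin{enumerate}
\item A class $V\in K_0(X)$ of rank $r$ has a Thom spectrum $\Th(V)$, which is a sphere of dimension $2r$. The assignment $\Th$ takes sums to tensor products, and $\Th(\cO)$ is the reduced suspension spectrum of $\PP^1$, which we also denote by $\PP^1$.
\item For a quasi-projective morphism $f$ there is an adjunction $f_!\dashv f^!$ satisfying the projection formula. In particular, $f^!(E\otimes F)\simeq f^*E\otimes f^!F$ for every sphere $E$.
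\item If $f$ is projective then $f_!=f_*$, and if $f$ is an open immersion then $f_!$ is extension by zero.
\item If $f$ is smooth, then $f^*$ has a left adjoint $f_\sharp$ which commutes with base change, and $f^!\simeq\Th(T_f)\otimes f^*$.
\end{enumerate}
\end{recoll}

\begin{notation}
The spectrum $I$ of \cite{BC} is characterized by
\[\pi_n\map(T,I)=\Hom(\pi_{-n}T,\Q_\ell/\Z_\ell).\]
We abbreviate $\map(T,I)$ to $IT$. The spectrum $I$ is $\ell$-power torsion and $0$-truncated, with $\pi_0I=\Q_\ell/\Z_\ell$. The groups $\pi_{-1}I$ and $\pi_{-2}I$ vanish for odd $\ell$. For $\ell=2$ both are $\Z/2$, and multiplication by $\eta\in\pi_1\Sph$ is an isomorphism $\pi_{-2}I\to\pi_{-1}I$.
\end{notation}

\begin{lem}\label{lem:BC}
Let $E$ be a sphere of dimension $n$ on $X$, and put $G=E\otimes I$.
\begin{enumerate}
\item For every abelian sheaf $M$, composition with $\Sigma^n\pi_nG\to G$ gives an equivalence
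\[\RHom(M,\pi_nG[n])\to\map(M,G).\]
\item If Postnikov towers converge in $\Shv(X)$, then $E\simeq\imap(I,G)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T$ be a bounded below spectrum with finitely generated homotopy groups. Since $G$ is truncated, any finite range of homotopy sheaves of $\imap(T,G)$ can be computed from a finite skeleton of $T$. So the formation of $\imap(T,G)$ commutes with taking stalks, and its stalks are $\Sigma^nIT$.

For $T=\Z$, this shows that $\imap(\Z,G)\to G$ is the $n$-connective cover. As $\imap(\Z,-)$ is right adjoint to the forgetful functor from sheaves of $\Z$-modules, we obtain (1).

For (2), put $T_m=\tau_{\leqslant m}(\Sph/\ell^m)$. Then $I\simeq\colim_mIT_m$. The canonical map $E\otimes T_m\to\imap(IT_m,G)$ is an equivalence on stalks, by Pontryagin duality for finite groups. Hence
\[\imap(I,G)\simeq\lim_m\tau_{\leqslant m+n}(E/\ell^m)\simeq E.\qedhere\]
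\end{proof}

We also need absolute purity with coefficients in $I$. The deformation argument is standard, compare \cite{DJK}.

\begin{lem}\label{lem:purity}
Let $i\colon Z\to Y$ be a closed immersion of regular quasi-projective $B$-schemes, with normal bundle $N$. Then $i^!I\simeq\Th(-N)\otimes I$.
\end{lem}
\begin{proof}
We may assume that $i$ has pure codimension $c$. Let $\iota\colon Z\times\mathbb A^1\to\widetilde Y$ be the deformation to the normal cone. The scheme $\widetilde Y$ is regular. The fiber of $\iota$ over $1$ is $i$, and its fiber over $0$ is the zero section $s$ of $N$. Let $\rho\colon Z\times\mathbb A^1\to Z$ be the projection. For a truncated $\ell$-power torsion spectrum $T$, consider the natural maps
\[(\iota^!T)|_1\to i^!T,\qquad(\iota^!T)|_0\to s^!T,\qquad\rho^*\rho_*\iota^!T\to\iota^!T.\]
Suppose that $T=\Z/\ell$. The first two maps are equivalences by Gabber's purity theorem and the compatibility of the cycle class with transversal base change \cite[Théorème 3.1.1 and \S2.3]{Rio}. The third is an equivalence by homotopy invariance, since $\iota^!T\simeq\Z/\ell(-c)[-2c]$.

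All functors involved are exact and commute with uniformly truncated filtered colimits. The three maps are therefore equivalences for $T=I$, which gives $i^!I\simeq\rho_*\iota^!I\simeq s^!I$. Finally, if $q\colon N\to Z$ is the projection, then $I\simeq s^!q^!I\simeq\Th(N)\otimes s^!I$.
\end{proof}

\section{Recollections on arithmetic duality}

We identify $\Shv(\Spec\R)$ with the category of spectra with an action of $C_2$. For a place $v$ of a number field $K$, let $\hG(K_v,F)$ be $\Gamma(K_v,F)$ if $v$ is finite, the Tate construction $F^{tC_2}$ if $v$ is real, and $0$ if $v$ is complex.

\begin{defn}
For $F\in\cD(B)$ put
\[\hG_c(B,F)=\fib\big(\Gamma(B,F)\to\Gamma(\Q_\ell,F)\oplus\hG(\R,F)\big).\]
For $f\colon X\to B$ quasi-projective and $F\in\cD(X)$, put $\hG_c(X,F)=\hG_c(B,f_!F)$. We write $\hH^i_c=\pi_{-i}\hG_c$.
\end{defn}

On abelian sheaves this is the modified cohomology with compact support of \cite[II.2]{Mil} and \cite{GS}.

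\begin{recoll}
Let $V\subset U$ be nonempty open subschemes of $\Spec\cO_K[1/\ell]$, and let $F\in\cD(U)$ be truncated. Excision gives an equivalence
\begin{equation}\label{eq:exc}
\Gamma(U,F)\simeq\Gamma(V,F)\times_{\prod_v\Gamma(K_v,F)}\prod\nolimits_v\Gamma(\cO_v,F),
\end{equation}
where $v$ runs over $U\setminus V$. By Recollection~\ref{rec:cont} it suffices to know this for abelian sheaves, where it is classical. Moreover, for truncated $F\in\cD(V)$ there is a natural fiber sequence
\begin{equation}\label{eq:PT}
\hG_c(V,F)\to\Gamma(V,F)\to\bigoplus_{v\notin V}\hG(K_v,F),
\end{equation}
in which the sum includes the archimedean places. For $V=\Spec\cO_K[1/\ell]$ this follows from base change along the finite morphism $V\to B$. The general case follows by applying \eqref{eq:exc} to the extension of $F$ by zero.
\end{recoll}

\begin{thm}[Artin--Verdier, Tate]\label{thm:classical}
Let $M$ denote a constructible $\ell$-power torsion abelian sheaf.
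\begin{enumerate}
\item Let $V\subset\Spec\cO_K[1/\ell]$ be open and nonempty. The sum of the local invariants induces an isomorphism $\hH^3_c(V,\mu)\cong\Q_\ell/\Z_\ell$. For all $i\in\Z$, the pairing
\[\Ext^{3-i}_V(M,\mu)\times\hH^i_c(V,M)\to\hH^3_c(V,\mu)\]
is a perfect pairing of finite groups. The groups $H^i(V,M)$ are finite.
\item Let $k$ be a nonarchimedean local field of characteristic different from $\ell$. Then $H^2(k,\mu)\cong\Q_\ell/\Z_\ell$, and $\Ext^{2-i}_k(M,\mu)\times H^i(k,M)\to H^2(k,\mu)$ is a perfect pairing of finite groups for all $i\in\Z$.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[II.2.6, II.3.1 and I.2]{Mil}. The statements there involve $\Gm$, which may be replaced by $\mu$ because $\Gm/\mu$ is uniquely $\ell$-divisible.
\end{proof}

The last input is the cohomology of $\Z[1/2]$. The fact that it is almost that of $\R$ underlies the model $\RP^\infty\vee S^1$ of Dwyer and Friedlander \cite{DF}. For a field $k$ over $B$, write $\Gamma(B,k;F)$ for the fiber of $\Gamma(B,F)\to\Gamma(k,F)$, and $H^i(B,k;F)$ for its homotopy group in degree $-i$.

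\begin{lem}\label{lem:Z2}
Let $\ell=2$.
\begin{enumerate}
\item We have $H^i(B,\Q_2;\Z/2)=0$ for $i\leqslant1$.
\item The map $H^i(B,\Z/2)\to H^i(\R,\Z/2)$ is surjective for all $i$ and bijective for $i\neq1$. Consequently $H^i(B,\R;\Z/2)=H^i(B,\R;\mu)=0$ for $i\geqslant2$.
\end{enumerate}
\end{lem}
\begin{proof}
As $\Pic(B)=0$, Kummer theory gives $H^1(B,\Z/2)=\{1,-1,2,-2\}$ and $H^2(B,\Z/2)=\Br(B)[2]$. None of $-1$, $2$, $-2$ is a square in $\Q_2$, which proves (1).

The assertions of (2) in degrees $0$ and $1$ are now clear. The group $\Br(B)$ is the kernel of the map $\Br(\Q_2)\oplus\Br(\R)\to\Q/\Z$, so it maps isomorphically to $\Br(\R)$. Degrees $i\geqslant3$ are covered by Tate's theorem \cite[I.4.10 and II.2.9]{Mil}. The vanishing for $\mu$ follows because $\mu$ is a filtered union of iterated extensions of $\Z/2$.
\end{proof}

\section{The dualizing sphere}

\begin{defn}
Let $X$ be a quasi-projective $B$-scheme. A sphere $E$ on $X$ is \emph{dualizing} if there is an equivalence $\map(F,E\otimes I)\simeq I\hG_c(X,F)$ which is natural in $F\in\cD(X)$. For a nonarchimedean local field we make the same definition with $\Gamma$ in place of $\hG_c$.
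\end{defn}

\begin{lem}\label{lem:unique}
Any two dualizing spheres are equivalent.
\end{lem}
\begin{proof}
The Yoneda lemma determines $E\otimes I\in\cD(X)$, and Lemma~\ref{lem:BC}(2) recovers $E$ from it.
\end{proof}

\begin{defn}
Let $p\colon C\to B$ be the conic $x^2+y^2+z^2=0$ if $\ell=2$, and the projective line if $\ell$ is odd. We put
\[\omega=\cofib(p_\sharp\Sph^\wedge_\ell\to\Sph^\wedge_\ell)\in\Shv(B)^\wedge_\ell,\qquad D=\omega\otimes I\in\cD(B).\]
\end{defn}

We write $\sigma$ for the real sign representation of $C_2$.

\begin{lem}\label{lem:omega}
The object $\omega$ is a sphere of dimension $3$, and $\pi_3D\cong\mu$. If $\ell=2$, the restriction of $\omega$ to $\Spec\R$ is the $2$-completion of $S^{3\sigma}$.
\end{lem}
\begin{proof}
The conic becomes isomorphic to $\PP^1$ over the étale cover $\Spec\Z[i,1/2]$. Thus $\omega$ is étale locally equivalent to $\Sigma\PP^1$, and so it is a sphere of dimension $3$. Its inverse is the fiber of $\Sph^\wedge_\ell\to p_*\Sph^\wedge_\ell$. The trace map of $p$ gives compatible equivalences
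\[\omega^{-1}\otimes\Z/\ell^r\simeq\fib(\Z/\ell^r\to p_*\Z/\ell^r)\simeq\Z/\ell^r(-1)[-3],\]
whence $\pi_3D\cong\mu$.

Let $\ell=2$. The comparison map $\Gamma(C_\CC,\Sph^\wedge_2)\to\map(\Sigma^\infty_+C(\CC),\Sph^\wedge_2)$ is equivariant for complex conjugation. It is the limit of the comparison maps with coefficients $\tau_{\leqslant m}(\Sph/2^m)$, so it is an equivalence by Artin's comparison theorem. Hence $\omega_\R$ is the completed unreduced suspension of $C(\CC)$.

A point of $C(\CC)$ has the form $[a+ib]$, where $a,b\in\R^3$ are orthogonal unit vectors. The map $[a+ib]\mapsto a\times b$ is a homeomorphism onto $S^2$ which turns conjugation into the antipodal map. So $C(\CC)$ is the unit sphere of $3\sigma$, whose unreduced suspension is $S^{3\sigma}$.
\end{proof}

In particular, there is a fiber sequence
\begin{equation}\label{eq:D}
\Sigma^3\mu\to D\to D',\qquad D'=\tau_{\leqslant2}D.
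\end{equation}
If $\ell$ is odd, then $D'$ is $0$-truncated. If $\ell=2$, the sheaves $\pi_2D$ and $\pi_1D$ are both the constant sheaf $\Z/2$. The following proposition is the main step. It says that the fundamental class of $B$ is spherical after twisting by $\omega$.

\begin{prop}\label{prop:inj}
The map $\hH^3_c(B,\mu)\to\pi_0\hG_c(B,D)$ is injective.
\end{prop}
\begin{proof}
By \eqref{eq:D}, we have to show that the boundary map
\[\delta\colon\pi_1\hG_c(B,D')\to\hH^3_c(B,\mu)\]
vanishes. If $\ell$ is odd, the Tate construction is zero on $\cD(\Spec\R)$. So $\hG_c(B,D')$ is $0$-truncated, and the source of $\delta$ is zero.

Let $\ell=2$. For $F\in\cD(B)$ there is a natural fiber sequence
\[\Sigma^{-1}F^{tC_2}\to\hG_c(B,F)\to\Gamma(B,\Q_2;F).\]
The only contributions to $\pi_1\Gamma(B,\Q_2;D')$ come from $H^1(B,\Q_2;\pi_2D)$ and $H^0(B,\Q_2;\pi_1D)$. Both vanish by Lemma~\ref{lem:Z2}(1). Hence $\pi_2(D')^{tC_2}\to\pi_1\hG_c(B,D')$ is surjective. By naturality, it now suffices to prove that the boundary map $\pi_2(D')^{tC_2}\to\pi_1(\Sigma^3\mu)^{tC_2}$ is zero. Equivalently, we must show that
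\begin{equation}\label{eq:tate}
\pi_1(\Sigma^3\mu)^{tC_2}\to\pi_1D^{tC_2}
\end{equation}
is injective.

Put $A=\Q_2/\Z_2$. By Lemma~\ref{lem:omega}, the restriction of $\Sigma^3\mu\to D$ to $\Spec\R$ is $S^{3\sigma}\otimes(A\to I)$, where $C_2$ acts trivially on $A$ and $I$. The cofiber of $S^0\to S^{3\sigma}$ is built from finitely many free cells. So $T^{tC_2}\to(S^{3\sigma}\otimes T)^{tC_2}$ is an equivalence for every $T$, and \eqref{eq:tate} is identified with the map $\pi_1A^{tC_2}\to\pi_1I^{tC_2}$.

For a spectrum $T$ with trivial action, consider the natural composite
\[\pi_1T^{tC_2}\to\pi_0T_{hC_2}\to\pi_0T.\]
It is injective for $T=A$, because $\pi_1A^{hC_2}=0$ and $\pi_0A_{hC_2}=A$. Since $\pi_0A\to\pi_0I$ is an isomorphism, the map $\pi_1A^{tC_2}\to\pi_1I^{tC_2}$ is injective.
\end{proof}

For local fields and for rational points we need a section of $D$. Let $\lambda\colon\Sigma^\infty\RP^\infty\to\Sph$ be the Kahn--Priddy map \cite{KP}. Its restriction to the bottom cell is $\eta$.

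\begin{prop}\label{prop:eps}
Let $\ell=2$. There is a class $\epsilon\in\pi_1\Gamma(B,D)$ whose image in $H^0(B,\pi_1D)=\Z/2$ is nonzero. The image of $\epsilon\eta$ in $H^0(B,\pi_2D)=\Z/2$ is then nonzero as well.
\end{prop}
\begin{proof}
We first work over $\R$. Let $P=(S^{-3\sigma})_{hC_2}$, the Thom spectrum of $-3\sigma$ over $\RP^\infty$. Then $\Gamma(\R,D)\simeq IP$, and the map to the stalk of $D$ is dual to the inclusion $S^{-3}\to P$ of the bottom cell. We claim that the image of $\eta^2$ in $\pi_{-1}P$ is nonzero.

This group is computed by the $0$-skeleton of $P$, which is the Thom spectrum of $-3\sigma$ over $\RP^3$. Quaternion multiplication trivializes $4\sigma$ over $\RP^3$, so this skeleton is $\Sigma^{-4}\Sigma^\infty\RP^4$. The map $\lambda$ sends $\eta^2$ on the bottom cell to $\eta^3$, which is nonzero \cite{Tod}. This proves the claim. Dually, there is a class
\[y\in\pi_1\Gamma(\R,D)=\pi_1\Gamma(\R,\tau_{\geqslant1}D)\]
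whose image $\bar y\in H^0(\R,\pi_1D)$ is nonzero.

The obstruction to extending $y$ over $B$ lies in $\pi_0\Gamma(B,\R;\tau_{\geqslant1}D)$. By Lemma~\ref{lem:Z2}(2) we have $H^2(B,\R;\pi_2D)=H^3(B,\R;\pi_3D)=0$, so this group injects into $H^1(B,\R;\pi_1D)$. The image of our obstruction there is the obstruction to extending $\bar y$. It vanishes because $\pi_1D$ is constant. This constructs $\epsilon$. The last assertion holds because $\eta\colon\pi_{-2}I\to\pi_{-1}I$ is an isomorphism.
\end{proof}

\begin{thm}\label{thm:base}
The sphere $\omega$ is dualizing on $B$. If $k$ is a nonarchimedean local field of characteristic different from $\ell$, then $\Sigma^{-1}\omega$ is dualizing on $\Spec k$.
\end{thm}
\begin{proof}
Let $\Phi$ be either $\hG_c(B,-)$ or $\Sigma^{-1}\Gamma(k,-)$. We have to show that $D$ represents $I\Phi$. In both cases $\pi_0\Phi(\Sigma^3\mu)=\Q_\ell/\Z_\ell$, and we claim that this group injects into $\pi_0\Phi(D)$. For $B$ this is Proposition~\ref{prop:inj}. For $k$, the kernel is the image of $\pi_2\Gamma(k,D')=H^0(k,\pi_2D)$ under the boundary map. This group is zero for odd $\ell$. For $\ell=2$ its generator lifts to $\epsilon\eta\in\pi_2\Gamma(k,D)$, so the boundary map is zero.

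Since $\Q_\ell/\Z_\ell$ is an injective abelian group, we may choose a retraction $\pi_0\Phi(D)\to\Q_\ell/\Z_\ell$. It defines a map of spectra $t\colon\Phi(D)\to I$, and thus a natural transformation
\[\theta_F\colon\map(F,D)\to\map(\Phi(F),\Phi(D))\xrightarrow{\ t\ }I\Phi(F).\]

Let $M$ be a constructible $\ell$-power torsion abelian sheaf. By Lemma~\ref{lem:BC}(1) we have $\RHom(M,\mu[3])\simeq\map(M,D)$. Under this equivalence $\pi_*\theta_M$ is adjoint to the pairing of Theorem~\ref{thm:classical}, by the choice of $t$. So $\theta_M$ is an equivalence. It also follows that $\Phi(M)$ is $(-3)$-connective.

The functor $\Phi$ commutes with uniformly truncated filtered colimits, because global sections and homotopy orbits do. Hence both conclusions hold for all $\ell$-power torsion abelian sheaves $M$. By dévissage, $\theta_F$ is an equivalence for all bounded $F$. Writing $F=\colim_m\tau_{\geqslant-m}F$, we see that it is one for all truncated $F$.

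Finally, let $F$ be arbitrary. By Recollection~\ref{rec:cont} and \cite[Lemma I.2.6]{NS} we have $\Phi(F)\simeq\lim_m\Phi(\tau_{\leqslant m}F)$. The fibers of the transition maps become arbitrarily highly connected. Hence $I\Phi(\tau_{\leqslant m}F)\to I\Phi(F)$ is an isomorphism on any given homotopy group once $m$ is large. The same is true of $\map(\tau_{\leqslant m}F,D)\to\map(F,D)$, because $D$ is truncated. Thus $\theta_F$ is an equivalence.
\end{proof}

\begin{rmk}
The proof used nothing about $\omega$ beyond Lemma~\ref{lem:omega}. By Lemma~\ref{lem:unique}, the properties listed there characterize $\omega$. For example, let $\ell=2$ and let $E$ be the unreduced suspension of $\Spec\Z[i,1/2]$. Both $E$ and $\Sigma^{-1}\PP^1$ restrict to $S^\sigma$ over $\R$, so $\omega\simeq\Sigma^{-1}\PP^1\otimes E^{\otimes2}$.
\end{rmk}

Now let $X$ be a regular quasi-projective $B$-scheme. Choose a closed immersion $i\colon X\to Y$ with $g\colon Y\to B$ smooth and quasi-projective, and let $N$ be its normal bundle. The virtual tangent bundle $T_X=[i^*T_g]-[N]\in K_0(X)$ does not depend on this choice.

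\begin{thm}\label{thm:regular}
The sphere $\omega_X=\Th(T_X)\otimes\omega$ is dualizing on $X$.
\end{thm}
\begin{proof}
Put $f=gi$. For $F\in\cD(X)$, Theorem~\ref{thm:base} gives
\[I\hG_c(X,F)\simeq\map(f_!F,D)\simeq\map(F,f^!D).\]
By Recollection~\ref{rec:six} and Lemma~\ref{lem:purity}, we have
\[f^!D\simeq i^!(\Th(T_g)\otimes\omega\otimes I)\simeq\Th(i^*T_g)\otimes\omega\otimes i^!I\simeq\omega_X\otimes I.\qedhere\]
\end{proof}

For number rings the Thom spectrum disappears, even in the presence of ramification.

\begin{cor}\label{cor:number}
Let $K$ be a number field and let $V\subset\Spec\cO_K[1/\ell]$ be open and nonempty. Then $\omega$ is dualizing on $V$.
\end{cor}
\begin{proof}
We have $K_0(V)=\Z\oplus\Pic(V)$. The class $T_V$ has rank $0$, and its determinant is the class of the different. The latter is a square by Hecke's theorem \cite[\S63]{Hec}. Hence $T_V=[L]-[L^{-1}]$ for some line bundle $L$.

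The Thom spectrum of $L$ is the unreduced suspension of the complement of its zero section. These complements are isomorphic for $L$ and $L^{-1}$, so $\Th(L)\simeq\Th(L^{-1})$ (compare \cite{Ron}). Thus $\Th(T_V)$ is trivial.
\end{proof}

\section{Nontriviality of the twist}

In this section $\ell=2$, and $\beta\in H^1(B,\F_2)$ is the Kummer class of $-1$.

\begin{recoll}
Let $E$ be a sphere of dimension $n$ on $X$. Then $\Sigma^{-n}E\otimes\F_2$ is an $\F_2$-local system of rank one, so it is canonically trivial. We obtain a Thom class $u\colon E\to\Sigma^n\F_2$, which freely generates $\pi_*\map(E,\F_2)$ over $H^*(X,\F_2)$. The Stiefel--Whitney classes of $E$ are defined by $\mathrm{Sq}^iu=w_i(E)u$. They commute with pullback and are unchanged by shifts. The class $w_1(E)$ is the monodromy character of $\pi_n(E\otimes\Z/4)$.
\end{recoll}

\begin{prop}\label{prop:sw}
In $H^*(B,\F_2)$ we have $w(\omega)=(1+\beta)^3$ and $w(\PP^1)=1+\beta$.
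\end{prop}
\begin{proof}
For both spheres $w_1$ is the character of $\mu_4$, which is $\beta$. By Lemma~\ref{lem:Z2}(2), the higher classes may be computed over $\R$. There $\omega$ becomes $S^{3\sigma}$ by Lemma~\ref{lem:omega}. The same comparison argument shows that $\PP^1$ becomes $\PP^1(\CC)=S^{1+\sigma}$. We conclude since $w(\sigma)=1+\beta$.
\end{proof}

\begin{rmk}
Let $X$ be regular, flat and projective over a ring of $S$-integers, with relative virtual tangent bundle $\tau$. By Theorem~\ref{thm:regular} and the proof of Corollary~\ref{cor:number}, its dualizing sphere is $\Th(\tau)\otimes\omega$. The total Stiefel--Whitney class of this sphere is $w(\tau)(1+\beta)^3=w(\tau+\cO^{\oplus3})$. This is exactly the class in the arithmetic Wu formula of \cite{CSZ}. The three trivial summands in that formula are thus the mod $2$ shadow of the three copies of $\sigma$ in Lemma~\ref{lem:omega}.
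\end{rmk}

\begin{thm}\label{thm:twist}
Let $k$ be a finitely generated field or a nonarchimedean local field, of characteristic different from $2$. The following are equivalent:
\begin{enumerate}
\item $-1$ is a sum of two squares in $k$;
\item $\omega_k\simeq\Sigma\PP^1$;
\item $\omega_k$ is a shift of the Thom spectrum of a virtual vector bundle.
\end{enumerate}
\end{thm}
\begin{proof}
If (1) holds, then $C_k$ has a rational point, so $C_k\cong\PP^1_k$ and (2) holds. Clearly (2) implies (3).

Assume (3), so that $\omega_k\simeq\Sigma^a(\PP^1)^{\otimes r}$ for some integers $a$ and $r$. Tensoring with $\Q_2/\Z_2$ gives $\Q_2/\Z_2(1)\cong\Q_2/\Z_2(r)$. The $2$-adic cyclotomic character of $k$ has infinite image, so $r=1$. By Proposition~\ref{prop:sw} we get
\[\beta^2=w_2(\omega_k)=w_2(\PP^1)=0\quad\text{in }H^2(k,\F_2).\]
So the quaternion algebra $(-1,-1)$ splits over $k$, which is equivalent to (1).
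\end{proof}

\begin{cor}
Let $X$ be a connected regular quasi-projective $\Z[1/2]$-scheme such that $-1$ is not a sum of two squares in its function field. Then no shift of the Thom spectrum of a virtual vector bundle is dualizing on $X$.

For a nonarchimedean local field $k$ of characteristic different from $2$, the sphere $\PP^1$ is dualizing if and only if $k$ is not an extension of $\Q_2$ of odd degree.
\end{cor}
\begin{proof}
For the first claim, apply Lemma~\ref{lem:unique} and Theorem~\ref{thm:regular}, restrict to the generic point, and use Theorem~\ref{thm:twist}. The second claim follows in the same way from Theorem~\ref{thm:base}, because $(-1,-1)$ is nonsplit over $k$ precisely when $k$ has odd degree over $\Q_2$.
\end{proof}

\section{Obstructing rational points}

Let $X$ be a smooth geometrically connected variety over a number field $K$. By a \emph{finite Galois spectrum} we mean a spectrum $F$ such that $\bigoplus_n\pi_nF$ is finite, together with an action of a finite quotient of $\mathrm{Gal}(\overline K/K)$. It defines a sheaf on $\Spec K$. The stable étale homotopy type of $X$ over $K$, in its profinite form, is the object that corepresents $F\mapsto\Gamma(X,F)$. The stable analogue of the obstruction sets of \cite{HS} is therefore the following.

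\begin{defn}\label{def:st}
Let $X(\Ad_K)^{\mathrm{st}}$ be the set of adelic points $(x_v)$ with the following property. For every finite Galois spectrum $F$ and every $c\in\pi_0\Gamma(X,F)$, there is a class in $\pi_0\Gamma(K,F)$ whose image in $\pi_0\Gamma(K_v,F)$ is $x_v^*c$ for every place $v$.
\end{defn}

This set contains $X(K)$. We first treat a variant in which the archimedean places are modified.

\begin{prop}\label{prop:points}
Let $(x_v)\in X(\Ad_K)^{\Br}$, let $F$ be a finite Galois spectrum, and let $c\in\pi_0\Gamma(X,F)$. Then there is $y\in\pi_0\Gamma(K,F)$ such that $y$ and $x_v^*c$ have the same image in $\pi_0\hG(K_v,F)$ for every place $v$.
\end{prop}
\begin{proof}
As $F$ is the finite sum of its primary parts, we may assume that it is $\ell$-power torsion. Choose a nonempty open $U\subset\Spec\cO_K[1/\ell]$ over which $F$ is unramified, and a smooth model $\cX\to U$ of $X$. After shrinking $U$, the class $c$ extends to $\cX$, and $x_v\in\cX(\cO_v)$ for all $v\in U$.

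Fix a nonempty open $V\subset U$. For a truncated sheaf $G\in\cD(V)$ and $b\in\pi_n\Gamma(\cX_V,G)$, let
\[o(b)\in\pi_{n-1}\hG_c(V,G)\]
be the image of $(x_v^*b)_{v\notin V}$ under the boundary map of \eqref{eq:PT}. This construction is additive in $b$ and natural in $G$. The class $o(b)$ vanishes if and only if $(x_v^*b)_{v\notin V}$ comes from $\pi_n\Gamma(V,G)$. We show in four steps that $o(c)=0$.

\emph{Step 1: $o(b)=0$ for $b\in H^2(\cX_V,\mu)$.} By Theorem~\ref{thm:classical}, the class $o(b)$ is identified with $\sum_{v\notin V}\inv_v(x_v^*b)$. The invariants at the places $v\in V$ are zero, as $\Br(\cO_v)=0$. So this sum is a Brauer--Manin pairing, and it vanishes by assumption.

\emph{Step 2: $o(a)=0$ for $a\in H^1(\cX_V,\Z/\ell)$.} For every $\phi\in\Ext^1_V(\Z/\ell,\mu)$ we have $\phi_*o(a)=o(\phi_*a)=0$ by Step 1. We conclude by Theorem~\ref{thm:classical}.

\emph{Step 3: $o(b)=0$ for $b\in\pi_1\Gamma(\cX_V,D)$.} If $\ell$ is odd, then $b$ comes from $H^2(\cX_V,\mu)$ by \eqref{eq:D}, and Step 1 applies.

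Let $\ell=2$. The class $\epsilon$ of Proposition~\ref{prop:eps} is pulled back from $V$, so $o(\epsilon)=0$. The scheme $\cX_V$ is connected. After subtracting $\epsilon$ if necessary, we may therefore assume that $b$ lifts to $b'\in\pi_1\Gamma(\cX_V,\tau_{\geqslant2}D)$. Let $a\in H^1(\cX_V,\Z/2)$ be the image of $b'$ under $\tau_{\geqslant2}D\to\Sigma^2\pi_2D$. Consider the map of sheaves on $B$
\[\Sigma\Sigma^\infty\RP^\infty\xrightarrow{\ \Sigma\lambda\ }\Sigma\Sph\xrightarrow{\ \epsilon\ }D.\]
Its source is $2$-connective, so it factors through $\tau_{\geqslant2}D$. It restricts to $\epsilon\eta$ on the bottom cell, so it is an isomorphism on $\pi_2$.

A $\Z/2$-torsor on a $B$-scheme $Y$ is a section of the constant sheaf of spaces $\RP^\infty$. It therefore gives a class in $\pi_0\Gamma(Y,\Sigma^\infty\RP^\infty)$. Composing with the map above, we obtain a map of sets
\[q\colon H^1(Y,\Z/2)\to\pi_1\Gamma(Y,\tau_{\geqslant2}D).\]
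It is natural in $Y$, and it is a section of the projection to $H^1(Y,\Z/2)$.

By Step 2 there is $a_0\in H^1(V,\Z/2)$ which restricts to $x_v^*a\in H^1(K_v,\Z/2)$ for all $v\notin V$. Here we use that the modification at archimedean places does not change $H^1$. Then $q(a_0)$ restricts to $x_v^*q(a)$ for all $v\notin V$, so $o(q(a))=0$. The difference $b'-q(a)$ comes from $H^2(\cX_V,\mu)$, so $o(b'-q(a))=0$ by Step 1. Hence $o(b')=0$, and so $o(b)=0$.

\emph{Step 4: $o(c)=0$.} By Corollary~\ref{cor:number} and the Yoneda lemma, every character of the finite $\ell$-group $\pi_{-1}\hG_c(V,F)$ factors through the map
\[\phi_*\colon\pi_{-1}\hG_c(V,F)\to\pi_0\hG_c(V,D)\]
induced by some $\phi\colon\Sigma F\to D$. By naturality and Step 3, every such map kills $o(c)$. So $o(c)=0$.

We have found a class in $\pi_0\Gamma(V,F)$ which agrees with $x_v^*c$ in $\pi_0\hG(K_v,F)$ for all $v\notin V$. For $v\in U\setminus V$ the class $x_v^*c$ comes from $\cO_v$, so our class extends to $U$ by \eqref{eq:exc}. Thus the set
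\[Y_V=\{y\in\pi_0\Gamma(U,F)\mid y=x_v^*c\text{ in }\pi_0\hG(K_v,F)\text{ for all }v\notin V\}\]
is nonempty. These sets decrease as $V$ shrinks, and $\pi_0\Gamma(U,F)$ is finite by Theorem~\ref{thm:classical}. So they have a common element, whose restriction to $\Spec K$ is the required class.
\end{proof}

\begin{thm}\label{thm:points}
We have $X(\Ad_K)^{\mathrm{st}}=X(\Ad_K)^{\Br}$.
\end{thm}
\begin{proof}
Since $X$ is smooth, every class in $\Br(X)$ comes from $H^2(X,\mu_n)$ for some $n$. Taking $F=\Sigma^2\mu_n$ and using the reciprocity law for $\Br(K)$, we get $X(\Ad_K)^{\mathrm{st}}\subset X(\Ad_K)^{\Br}$.

Conversely, let $(x_v)\in X(\Ad_K)^{\Br}$, and let $F$ and $c$ be as in Definition~\ref{def:st}. Replacing $F$ by $\tau_{\geqslant0}F$ changes none of the groups in that definition, so we may assume that $F$ is connective. As $X$ is geometrically connected, the image of $c$ in $H^0(X,\pi_0F)$ is a Galois invariant element $c_0\in\pi_0F$. Let $N$ be its order, and put
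\[\widetilde F=F\times_{\pi_0F}\Z/2N,\]
where $1\in\Z/2N$ maps to $c_0$. This is a connective finite Galois spectrum with $\pi_0\widetilde F=\Z/2N$. We call the image of a section of $\widetilde F$ in $\Z/2N$ its degree. The class $c$ lifts to a class $\tilde c\in\pi_0\Gamma(X,\widetilde F)$ of degree $1$.

Apply Proposition~\ref{prop:points} to $\tilde c$, and let $\tilde y$ be the resulting class. Put
\[d_v=\tilde y|_{K_v}-x_v^*\tilde c\in\pi_0\Gamma(K_v,\widetilde F).\]
We have $d_v=0$ at the finite places. In particular $\tilde y$ has degree $1$, so every $d_v$ has degree $0$. This gives $d_v=0$ at the complex places.

If $v$ is real, then $d_v$ vanishes in $\pi_0\widetilde F^{tC_2}$. So it is the norm of an element $m\in\pi_0\widetilde F_{hC_2}=\Z/2N$. Its degree is $2m$, whence $m$ is a multiple of $N$. Therefore $m$ maps to zero in $\pi_0F_{hC_2}$, and $d_v$ maps to zero in $\pi_0\Gamma(K_v,F)$. The image of $\tilde y$ in $\pi_0\Gamma(K,F)$ thus restricts to $x_v^*c$ at every place.
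\end{proof}

\end{document}
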